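\documentclass[10pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title[Royden's theorems for asymptotic Teichm\"uller spaces]{On the locality of the Schwarzian derivative and Royden's theorems for asymptotic Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we use a local estimate for the Schwarzian derivative to prove that every holomorphic disk in the asymptotic Teichm\"uller space of a hyperbolic Riemann surface lifts to a holomorphic disk of Beltrami coefficients. It follows that the Kobayashi and Teichm\"uller metrics agree on every asymptotic Teichm\"uller space. We then prove that every biholomorphic automorphism of the universal asymptotic Teichm\"uller space is induced by a unique quasisymmetric homeomorphism of the circle.
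\end{abstract}

\maketitle
\pagestyle{plain}

\section{{\bf Introduction}}
We begin with notation. We write $\Delta$ for the unit disk, $S^1$ for its boundary and $\Delta^*$ for its exterior in the Riemann sphere $\widehat{\mathbb C}$. Area measure is $dA$. The hyperbolic distance $\rho$ in $\Delta$ is normalized by $\rho(0,r)=\tanh^{-1}r$, and $D(z,r)$ is the hyperbolic disk with center $z$ and radius $r$. The group of conformal automorphisms of $\Delta$ is denoted by $G$. It acts on $L^\infty(\Delta)$ by
$$g^*\mu=(\mu\circ g)\,\overline{g'}/g'.$$
The {\em Schwarzian derivative} of a locally univalent function $f$ is $S_f=(f''/f')'-\frac12(f''/f')^2$.

Let $R=\Delta/\Gamma$ be a hyperbolic Riemann surface, where $\Gamma\subset G$ is discrete and torsion free. Let $L^\infty(R)$ be the space of $\Gamma$-invariant elements of $L^\infty(\Delta)$, and let $M(R)$ be its open unit ball. An element $\mu\in L^\infty(R)$ {\em vanishes at infinity} if, for each $\varepsilon>0$, we have $|\mu|<\varepsilon$ almost everywhere outside some compact subset of $R$. For $\mu\in M(R)$, let $f^\mu$ be the quasiconformal mapping of $\widehat{\mathbb C}$ which has complex dilatation $\mu$ in $\Delta$, is conformal in $\Delta^*$, and has there an expansion
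\begin{equation}\label{exp}
f^\mu(z)=z+\frac{b_1}{z}+\frac{b_2}{z^2}+\frac{b_3}{z^3}+\cdots.
\end{equation}
Write $\mu\sim\nu$ if $f^\mu=f^\nu$ in $\Delta^*$. Write $\mu\approx\nu$ if $\mu-\nu'$ vanishes at infinity for some $\nu'\sim\nu$. The {\em Teichm\"uller space} and the {\em asymptotic Teichm\"uller space} of $R$ are
$$T(R)=M(R)/\!\sim,\qquad AT(R)=M(R)/\!\approx.$$
The class of $\mu$ in $AT(R)$ is denoted by $[\mu]_{AT}$. The {\em universal} asymptotic Teichm\"uller space $AT(\Delta)$ is the space of quasisymmetric homeomorphisms of $S^1$ modulo symmetric ones. It was introduced by Gardiner and Sullivan \cite{GS}. The general theory is due to Earle, Gardiner and Lakic \cite{EGL1,EGL2,GL}. They showed that $AT(R)$ is a complex Banach manifold, which carries the {\em Teichm\"uller metric}
$$d_{AT}(x,y)=\inf\left\{\tanh^{-1}\left\|\frac{\mu-\nu}{1-\overline\nu\mu}\right\|_\infty:\ [\mu]_{AT}=x,\ [\nu]_{AT}=y\right\}.$$

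Royden \cite{Ro} proved two fundamental theorems on the Teichm\"uller space of a closed surface. The first says that the Teichm\"uller metric is the {\em Kobayashi metric}, that is, the largest pseudometric for which all holomorphic maps from $(\Delta,\rho)$ are $1$-Lipschitz. The second says that every biholomorphic automorphism comes from a quasiconformal self-mapping of the surface. Gardiner \cite{Ga} extended the first theorem to all spaces $T(R)$; see also \cite{EKK}. After work of Earle and Gardiner \cite{EG} and others, Markovic \cite{Ma} extended the second to all surfaces of non-exceptional type. As far as we know, the corresponding questions for $AT(R)$ have remained open since these spaces were introduced, even for $R=\Delta$. In this paper we settle the first question for every $R$, and the second for the universal space.

Our basic result is a lifting theorem.

\begin{theorem}\label{lift}
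Let $R$ be a hyperbolic Riemann surface, let $x:\Delta\to AT(R)$ be holomorphic, and let $[\mu_0]_{AT}=x(0)$. Then there is a holomorphic map $\nu:\Delta\to M(R)$ such that $\nu(0)=\mu_0$ and $[\nu(\lambda)]_{AT}=x(\lambda)$ for all $\lambda\in\Delta$.
\end{theorem}

From Theorem \ref{lift} we deduce

\begin{theorem}\label{kob}
For every hyperbolic Riemann surface $R$, the Kobayashi metric of $AT(R)$ is equal to the Teichm\"uller metric $d_{AT}$.
\end{theorem}

Let $h$ be a sense-preserving quasisymmetric homeomorphism of $S^1$, and let $w$ be a quasiconformal extension of $h$ to $\Delta$. Sending $\mu$ to the complex dilatation of $f^\mu\circ w$ defines a biholomorphic automorphism $R_h$ of $AT(\Delta)$, which depends only on $h$; see \cite{EGL1,GS}. These {\em right translations} form a group which acts transitively on $AT(\Delta)$.

\begin{theorem}\label{aut}
Every biholomorphic automorphism of $AT(\Delta)$ is equal to $R_h$ for a unique sense-preserving quasisymmetric homeomorphism $h$ of $S^1$.
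\end{theorem}

\begin{remark}
It is elementary that the Kobayashi metric of $AT(R)$ is at most $d_{AT}$. In the other direction, the closest result known to us is due to Miyachi \cite{Mi}, who proved that the invariant distances on $AT(R)$ are complete. The equality of the two metrics was known on the fiber of $T(R)\to AT(R)$ over the base point; see \cite{EGL2,HJW}. Fletcher \cite{Fl} proved that the asymptotic Teichm\"uller spaces of all surfaces of infinite analytic type are locally bi-Lipschitz equivalent. Our proof of Theorem \ref{aut} needs the exact value of the Kobayashi metric.
\end{remark}

\begin{remark}
We take our starting point from Jin's paper \cite{J} on the multiplier operator induced by $S_f$. In \cite[Lemma 3.4]{J}, an inequality of Astala and Zinsmeister \cite{AZ} bounds $S_f(z)$ by an average of the dilatation over a region of bounded hyperbolic size, up to a small tail. This shows that near $S^1$ the multiplier is governed by the boundary dilatation alone. We prove a version of this inequality for the difference of two Schwarzian derivatives. It allows us to replace the parameter of a family of Schwarzian derivatives by a slowly varying function on $R$ without losing univalence. The device is similar to the use of quasicentral approximate units in lifting problems for $C^*$-algebras \cite{Ar}.
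\end{remark}

Section 2 contains the local estimates, and Section 3 the proofs of Theorems \ref{lift} and \ref{kob}. In Section 4 we show that each linear isometry of the tangent space of $AT(\Delta)$ is given by a homeomorphism of a compact $G$-space and a unimodular factor. These homeomorphisms are classified in Section 5. In Section 6 we remove the factor and prove Theorem \ref{aut}. Section 7 contains some remarks.

\section{{\bf Locality of the Schwarzian derivative}}
Let $\B(R)$ be the closed subspace of $L^\infty(R)$ formed by the functions $(1-|z|^2)^2\phi(\bar z)$ with $\phi$ analytic in $\Delta$. Let $\B_0(R)$ consist of its elements which vanish at infinity. For $\mu\in M(R)$ we record the Schwarzian derivative of $f^\mu$ in the form
\begin{equation}\label{psi}
\begin{split}
\Psi(\mu)(z)&=-\tfrac12(1-|z|^2)^2\,\bar z^{-4}S_{f^\mu}(1/\bar z)\\
&=3(1-|z|^2)^2\left[b_1+4b_2\bar z+(10b_3+2b_1^2)\bar z^2+\cdots\right].
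\end{split}
\end{equation}
Then $\Psi:M(R)\to\B(R)$ is bounded and holomorphic. Its derivative at $0$ is
$$P\mu(z)=\frac3\pi(1-|z|^2)^2\iint_\Delta\frac{\mu(\zeta)}{(1-\zeta\bar z)^4}\,dA(\zeta),$$
which is a projection of $L^\infty(R)$ onto $\B(R)$. Both $\Psi$ and $P$ commute with $g^*$ for $g\in G$. The map $\Psi$ induces the Bers embedding, and we identify $T(R)$ with the open set $\Psi(M(R))\subset\B(R)$. For these facts see \cite{GL,L}. We also need the following known results.

\begin{proposition}\label{known}
{\rm (i)} We have $T(R)=T(\Delta)\cap\B(R)$, and $\Psi:M(R)\to T(R)$ has a continuous right inverse \cite{DE,Tu}.

{\rm (ii)} For each $k<1$ there is $\varepsilon(k)>0$ such that $T(\Delta)$ contains the ball in $\B(\Delta)$ of radius $\varepsilon(k)$ about $\Psi(\mu)$ whenever $\|\mu\|_\infty\le k$ \cite{Ah}.

{\rm (iii)} If $u:\Delta\to T(R)$ is holomorphic and $\Psi(\mu_0)=u(0)$, then $u=\Psi\circ\nu$ for a holomorphic $\nu:\Delta\to M(R)$ with $\nu(0)=\mu_0$ \cite{EKK}.

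{\rm (iv)} We have $\mu\approx\nu$ if and only if $\Psi(\mu)-\Psi(\nu)\in\B_0(R)$. The induced map takes $AT(R)$ biholomorphically onto a bounded domain in $\B(R)/\B_0(R)$ \cite{EGL1,EMS}.
\end{proposition}

We identify $AT(R)$ with the domain in (iv), and we write $[\varphi]$ for the class of $\varphi\in\B(R)$ modulo $\B_0(R)$.

For $z\in\Delta$, consider the probability measure
$$dA_z(\zeta)=\frac{(1-|z|^2)^2}{\pi|1-\zeta\bar z|^4}\,dA(\zeta).$$
It is the image of $dA/\pi$ under any $g\in G$ with $g(0)=z$. Thus $A_z(\Delta\setminus D(z,r))$ does not depend on $z$, and it tends to $0$ as $r\to\infty$. Clearly
\begin{equation}\label{locP}
|P\mu(z)|\le3\iint_\Delta|\mu|\,dA_z.
\end{equation}
In particular $\|P\|\le3$, and $P\mu\in\B_0(R)$ if $\mu$ vanishes at infinity. The next lemma is the nonlinear counterpart of (\ref{locP}).

\begin{lemma}\label{loc}
For each $k<1$ there are finite constants $s=s(k)$ and $C(k)$ such that, if $\|\mu\|_\infty\le k$ and $\|\nu\|_\infty\le k$, then
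$$|\Psi(\mu)(z)-\Psi(\nu)(z)|\le C(k)\left(\iint_\Delta|\mu-\nu|^s\,dA_z\right)^{1/s},\quad z\in\Delta.$$
\end{lemma}

\begin{proof}
Since $\Psi$ commutes with $G$, we may take $z=0$. Extend $\mu$ and $\nu$ by zero. Let $\mathbf S$ be the Beurling transform and put $\sigma_\mu=\bar\partial f^\mu$. We use the standard formulas (see \cite[Chapter 5]{AIM})
\begin{equation}\label{neu}
\partial f^\mu=1+\mathbf S\sigma_\mu,\qquad \sigma_\mu=\mu+\mu\mathbf S\sigma_\mu,\qquad b_n=\frac1\pi\iint_\Delta\sigma_\mu(\zeta)\zeta^{n-1}dA(\zeta).
\end{equation}
Choose $p>2$ with $k\|\mathbf S\|_{L^p\to L^p}<1$. Then $\|\partial f^\mu\|_{L^p(\Delta)}\le C_1(k)$. We have
$$\sigma_\mu-\sigma_\nu=(\mu-\nu)\partial f^\mu+\nu\,\mathbf S(\sigma_\mu-\sigma_\nu),$$
and $\mathbf S$ is an isometry of $L^2$. With $1/s+1/p=1/2$, H\"older's inequality gives
$$(1-k)\|\sigma_\mu-\sigma_\nu\|_{L^2}\le C_1(k)\|\mu-\nu\|_{L^s}.$$
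Since $\Psi(\mu)(0)=\frac3\pi\iint_\Delta\sigma_\mu\,dA$, the lemma follows.
\end{proof}

Let $t\mapsto\mu_t$, $0\le t\le1$, be a continuous path in $L^\infty(\Delta)$, and let $\chi:\Delta\to[0,1]$ be continuous. We put
$$\mu_\chi(z)=\mu_{\chi(z)}(z).$$
More precisely, $\mu_\chi$ is the limit in $L^\infty$ of the functions obtained in this way from piecewise constant paths which converge uniformly to the given one.

\begin{lemma}\label{slow}
Let $\chi_n:\Delta\to[0,1]$ be $\frac1n$-Lipschitz with respect to $\rho$. Then
$$\sup_{z\in\Delta}\big|P(\mu_{\chi_n})(z)-(P\mu_t)(z)|_{t=\chi_n(z)}\big|\to0,\quad n\to\infty.$$
If the path lies in $M(\Delta)$, the same is true with $\Psi$ in place of $P$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a bounded, continuous, nondecreasing modulus of continuity for the path. Fix $z$ and let $t=\chi_n(z)$. Then $|\mu_{\chi_n}(\zeta)-\mu_t(\zeta)|\le\varpi(\rho(z,\zeta)/n)$ for almost all $\zeta$. Hence, for $s\ge1$,
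$$\iint_\Delta|\mu_{\chi_n}-\mu_t|^s\,dA_z\le\iint_\Delta\varpi(\rho(0,\zeta)/n)^s\,dA_0(\zeta).$$
The right side is independent of $z$ and tends to $0$. Now apply (\ref{locP}), or Lemma \ref{loc} with $k=\max_t\|\mu_t\|_\infty$.
\end{proof}

\section{{\bf Proof of Theorems \ref{lift} and \ref{kob}}}

\subsection{A gluing operator}
Fix a point of $R$. Let $\chi_n$ be the minimum of $1$ and $\frac1n$ times the hyperbolic distance on $R$ to this point. We regard $\chi_n$ as a $\Gamma$-invariant $\frac1n$-Lipschitz function on $\Delta$. For a continuous path $\gamma=(\gamma_t)_{0\le t\le1}$ in $\B(R)$, define
$$E_n\gamma=P(\gamma_{\chi_n})\in\B(R).$$
Then $E_n$ is a complex linear operator on $C([0,1],\B(R))$ of norm at most $3$, and it sends each constant path to its value. Since $\chi_n=1$ outside a compact subset of $R$, we have
\begin{equation}\label{end}
E_n\gamma-\gamma_1=P(\gamma_{\chi_n}-\gamma_1)\in\B_0(R).
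\end{equation}
We call $\gamma$ {\em admissible} if $\gamma_0\in T(R)$ and $[\gamma_t]\in AT(R)$ for all $t$.

\begin{proposition}\label{glue}
Let $\mathcal K\subset C([0,1],\B(R))$ be a compact set of admissible paths. Then $E_n(\mathcal K)\subset T(R)$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
Fix $\gamma\in\mathcal K$. We first construct a continuous path $(\psi_t)$ in $\B_0(R)$ such that $\psi_0=0$ and $\gamma_t+\psi_t\in T(R)$ for all $t$. The set
$$\mathcal O=\{(t,\psi)\in[0,1]\times\B_0(R):\ \gamma_t+\psi\in T(R)\}$$
is open, and each slice $\mathcal O_t$ is nonempty. Each slice is also path connected. Indeed, by Proposition \ref{known}(iv), two points of $T(R)$ in the class $[\gamma_t]$ can be written as $\Psi(\mu)$ and $\Psi(\nu)$ with $\mu-\nu$ vanishing at infinity. The image under $\Psi$ of the segment from $\mu$ to $\nu$ stays in this class.

Choose $0=t_0<\cdots<t_l=1$ and $\psi^1,\dots,\psi^l$ with $[t_{j-1},t_j]\times\{\psi^j\}\subset\mathcal O$, and put $\psi^0=0$. Join $\psi^{j-1}$ to $\psi^j$ by a path in $\mathcal O_{t_{j-1}}$. By compactness, this path lies in $\mathcal O_t$ for all $t$ in a short interval beginning at $t_{j-1}$. Let $\psi_t$ run through it during that interval, and then stay at $\psi^j$ until the time $t_j$. This gives $(\psi_t)$.

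By Proposition \ref{known}(i), there is a continuous path $(\mu_t)$ in $M(R)$ with $\Psi(\mu_t)=\gamma_t+\psi_t$. Let $k=\max_t\|\mu_t\|_\infty<1$. Since $P\gamma_t=\gamma_t$, Lemma \ref{slow} gives
$$\|E_n\gamma-\gamma_{\chi_n}\|_\infty\to0,\qquad\|\Psi(\mu_{\chi_n})-\gamma_{\chi_n}-\psi_{\chi_n}\|_\infty\to0.$$
We also have $\|\psi_{\chi_n}\|_\infty\to0$. To see this, note that the $\psi_t$ form a compact subset of $\B_0(R)$, so they are uniformly small outside a large compact subset of $R$. On that compact set, $\chi_n\to0$ uniformly, and $\|\psi_t\|_\infty\to0$ as $t\to0$. Consequently
$$\|E_n\gamma-\Psi(\mu_{\chi_n})\|_\infty\to0.$$
Since $\|\mu_{\chi_n}\|_\infty\le k$, Proposition \ref{known}(i) and (ii) show that, for large $n$, the ball in $\B(R)$ of radius $\varepsilon(k)/2$ about $E_n\gamma$ lies in $T(R)$. For these $n$, the operator $E_n$ maps the ball of radius $\varepsilon(k)/6$ about $\gamma$ into $T(R)$. Finitely many such balls cover $\mathcal K$, and the proposition follows.
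\end{proof}

\subsection{Proof of Theorem \ref{lift}}
The map $x:\Delta\to\B(R)/\B_0(R)$ is bounded, so its Taylor coefficients are bounded. Choosing bounded representatives for them, we get a holomorphic map $\varphi:\Delta\to\B(R)$ with $[\varphi(\lambda)]=x(\lambda)$ and $\varphi(0)=\Psi(\mu_0)$.

Let $r_j=1-2^{-j}$ for $j\ge0$. We construct $\B(R)$-valued maps $u_j$, holomorphic in a neighborhood of $\overline\Delta$, such that
\begin{equation}\label{ind}
u_j(0)=\varphi(0),\qquad u_j(\lambda)\in T(R),\qquad[u_j(\lambda)]=x(r_j\lambda),\qquad|\lambda|\le1.
\end{equation}
Take $u_0\equiv\varphi(0)$. Given $u_j$, put
$$\gamma^\lambda_t=u_j(\lambda)+\varphi\big((r_j+2^{-j-1}t)\lambda\big)-\varphi(r_j\lambda),\quad0\le t\le1.$$
The path $\gamma^\lambda$ depends holomorphically on $\lambda$ near $\overline\Delta$, and it is admissible for $|\lambda|\le1$. By Proposition \ref{glue}, there is $n$ such that $u_{j+1}(\lambda):=E_n\gamma^\lambda$ belongs to $T(R)$ for $|\lambda|\le1$. The other conditions in (\ref{ind}) follow from (\ref{end}) and the fact that $\gamma^0$ is constant. Moreover,
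$$\|u_{j+1}(\lambda)-u_j(\lambda)\|_\infty\le3\cdot2^{-j-1}\max_{|\lambda'|\le|\lambda|}\|\varphi'(\lambda')\|_\infty,\quad\lambda\in\Delta.$$
Hence $u_j$ converges locally uniformly in $\Delta$ to a holomorphic map $u$ with values in the closure of $T(R)$. It satisfies $u(0)=\Psi(\mu_0)$ and $[u(\lambda)]=x(\lambda)$.

Let $f_\lambda$ be the function in $\Delta^*$, normalized as in (\ref{exp}), whose Schwarzian derivative corresponds to $u(\lambda)$ by (\ref{psi}). It is univalent, being a limit of normalized univalent functions, and it depends holomorphically on $\lambda$. So $f_\lambda\circ f_0^{-1}$ is a holomorphic motion of $f_0(\Delta^*)$. By S{\l}odkowski's theorem \cite{Sl}, each map of a holomorphic motion over $\Delta$ extends to a quasiconformal mapping of $\widehat{\mathbb C}$. Since $f_0$ has such an extension, so does $f_\lambda$. Thus $u(\lambda)\in T(\Delta)\cap\B(R)=T(R)$. Proposition \ref{known}(iii) now completes the proof. \qed

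\subsection{Proof of Theorem \ref{kob}}
Let $d_K$ be the Kobayashi metric of $AT(R)$. Let $x:\Delta\to AT(R)$ be holomorphic, let $\nu$ be a lift given by Theorem \ref{lift}, and fix $\lambda_0\in\Delta$. The map
$$\lambda\mapsto\frac{\nu(\lambda)-\nu(\lambda_0)}{1-\overline{\nu(\lambda_0)}\nu(\lambda)}$$
is holomorphic from $\Delta$ to $M(R)$ and vanishes at $\lambda_0$. The Schwarz lemma gives $d_{AT}(x(\lambda),x(\lambda_0))\le\rho(\lambda,\lambda_0)$. Hence $d_{AT}\le d_K$.

Conversely, let $\mu\ne\nu$ belong to $M(R)$. Put $\sigma=(\mu-\nu)/(1-\overline\nu\mu)$ and $k=\|\sigma\|_\infty$. The holomorphic disk $\lambda\mapsto(\nu+\lambda\sigma/k)/(1+\overline\nu\lambda\sigma/k)$ in $M(R)$ takes the values $\nu$ at $0$ and $\mu$ at $k$. So $d_K([\mu]_{AT},[\nu]_{AT})\le\tanh^{-1}k$, and $d_K\le d_{AT}$. \qed

\medskip
We shall also need the infinitesimal form of this result. For $v\in\B(R)/\B_0(R)$, let
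$$N(v)=\inf\{\|\mu\|_\infty:\ \mu\in L^\infty(R),\ [P\mu]=v\}.$$
This norm is equivalent to the quotient norm.

\begin{lemma}\label{inf}
If $F$ is a biholomorphic automorphism of $AT(R)$ with $F(0)=0$, then $F'(0)$ is a surjective linear isometry for the norm $N$.
\end{lemma}

\begin{proof}
Let $N(v)<1$, and choose $\mu\in M(R)$ with $[P\mu]=v$. By Theorem \ref{lift}, we have $F([\Psi(\lambda\mu)])=[\Psi(\nu(\lambda))]$ for a holomorphic $\nu:\Delta\to M(R)$ with $\nu(0)=0$. Then $F'(0)v=[P\nu'(0)]$ and $\|\nu'(0)\|_\infty\le1$. So $F'(0)$ has norm at most $1$. The same argument applies to $F^{-1}$.
\end{proof}

\section{{\bf Isometries of the tangent space of $AT(\Delta)$}}
From now on $R=\Delta$. We write $\B$ and $\B_0$ for $\B(\Delta)$ and $\B_0(\Delta)$, and $X$ for $\B/\B_0$ with the norm $N$. As in \cite{Ro,EG,Ma}, we study isometries through their action on the dual space. To describe it we use all limits of $g^*\varphi$ as $g\to\infty$, in the manner of the theory of limit operators \cite{RRS}.

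\subsection{The space $\Omega$}
Give $G$ a left-invariant Riemannian distance $d$, and let $e$ be the identity. The map $g\mapsto g(0)$ is a Lipschitz quasi-isometry from $G$ onto $(\Delta,\rho)$. The group $G$ is unimodular. We normalize its Haar measure $dg$ so that its image under this map is $(1-|z|^2)^{-2}dA$.

Let $\U$ be the $C^*$-algebra of bounded uniformly continuous functions on $(G,d)$, and let $\overline G$ be its maximal ideal space. It contains $G$ as a dense open set. Put
$$\Omega=\overline G\setminus G,\qquad\text{so that}\qquad C(\Omega)=\U/C_0(G).$$
For $f\in\U$, the map $v\mapsto f(\,\cdot\,v)$ is norm continuous from $G$ to $\U$. Hence right multiplication extends to a jointly continuous right action of $G$ on $\overline G$, which preserves $\Omega$.

For $E\subset G$, let $E^*=\overline E\cap\Omega$. A set $\Lambda\subset G$ is {\em $\delta$-separated} if its distinct points are at distance at least $\delta$, and {\em separated} if this holds for some $\delta>0$. Every bounded function on such a set extends to an element of $\U$. So $\overline\Lambda$ is the Stone--\v Cech compactification $\beta\Lambda$. In particular, the clopen subsets of $\Lambda^*$ are the sets $E^*$ with $E\subset\Lambda$, and $E^*$ determines $E$ up to a finite set.

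\begin{lemma}\label{box}
{\rm (a)} Let $U\subset G$ be a compact set containing the closed unit ball about $e$. There are finitely many separated sets $\Lambda_j$ such that the sets $\Lambda_j^*U$ cover $\Omega$, and $(\omega,v)\mapsto\omega v$ is injective on each $\Lambda_j^*\times U$.

{\rm (b)} The action of $G$ on $\Omega$ is free.

{\rm (c)} Suppose that $a_n,b_n\to\infty$ in $G$, and that the two sequences have the same limit in $\overline G$ along every free ultrafilter on $\mathbb N$. Then $d(a_n,b_n)\to0$.
\end{lemma}

Part (b) is a case of a theorem of Veech \cite{Ve}.

\begin{proof}
Let $U_1$ be the closed unit ball about $e$, and let $\Lambda$ be a maximal $1$-separated set. Then $\Lambda U_1=G$, so $\Lambda^*U_1=\Omega$. Join distinct $a,b\in\Lambda$ if $d(aU,bU)<1$. This graph has bounded degree, so $\Lambda$ splits into finitely many sets $\Lambda_j$ containing no edge. Let $f_1$ be a bounded function on $\Lambda_j$, and let $f_2$ be a continuous function supported in the $\frac13$-neighborhood of $U$. Then $\sum_{a\in\Lambda_j}f_1(a)f_2(a^{-1}g)$ belongs to $\U$, and its value at $\omega v$ is $f_1(\omega)f_2(v)$ for $(\omega,v)\in\Lambda_j^*\times U$. This proves (a).

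Suppose that $\omega g=\omega$. Apply this construction with $U=U_1\cup U_1g$, and write $\omega=\omega_0v$ with $\omega_0\in\Lambda_j^*$ and $v\in U_1$. Injectivity gives $vg=v$, which proves (b).

If (c) fails, we may assume that $d(a_n,b_n)\ge\varepsilon>0$ for all $n$. Since both sequences tend to infinity, we can pass to a subsequence for which the sets $\{a_n\}$ and $\{b_n\}$ are at distance at least $\varepsilon$. Their closures in $\overline G$ are then disjoint, a contradiction.
\end{proof}

\subsection{The dual space of $X$}
Let $\Q$ be the space of integrable analytic functions in $\Delta$, with the $L^1$ norm. For $\mu\in L^\infty(\Delta)$ and $q\in\Q$, define functions on $G$ by
$$\widehat\mu(g)=\mu(g(0))\,\overline{g'(0)}/g'(0),\qquad\check q(g)=q(g(0))\,g'(0)^2.$$
Both maps are isometric, and $\int_G\widehat\mu\,\check q\,dg=\iint_\Delta\mu q\,dA$. We have $\widehat\mu(gv)=\widehat{g^*\mu}(v)$. Similarly, $v\mapsto\check q(gv)$ is the function attached to $(q\circ g)g'^2$. Put
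$$\kappa(g)=\frac3\pi g'(0)^2,\qquad\PP f(g)=\int_Gf(gv)\kappa(v)\,dv,\quad f\in L^\infty(G).$$
Then $\kappa\in L^1(G)$ and $\PP\widehat\mu=\widehat{P\mu}$. The operator $\PP$ maps $L^\infty(G)$ into $\U$, and $C_0(G)$ into itself.

Let $\iota_t(z)=e^{it}z$. For $f\in L^\infty(G)$, the average $\frac1{2\pi}\int_0^{2\pi}f(g\iota_t)e^{2it}dt$ is equal to $\widehat\mu(g)$ for some $\mu$. Since $\check q(g\iota_t)=e^{2it}\check q(g)$, this $\mu$ satisfies
\begin{equation}\label{av}
\|\mu\|_\infty\le\|f\|_\infty,\qquad\PP f=\widehat{P\mu},\qquad\int_Gf\check q\,dg=\iint_\Delta\mu q\,dA.
\end{equation}
So $\PP$ is a projection onto $\{\widehat\varphi:\varphi\in\B\}$. It induces the projection $\PP f(\omega)=\int_Gf(\omega v)\kappa(v)dv$ of $C(\Omega)$. We identify $x=[\varphi]\in X$ with the function $\widehat\varphi|_\Omega$, so that $X=\PP C(\Omega)$.

As $g\in G$ tends to a point $\omega\in\Omega$, the functions $g^*\varphi$ converge locally uniformly to an element $\pi_\omega x$ of $\B$. This follows from Montel's theorem and the formula
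$$\widehat{\pi_\omega x}(v)=\lim_{g\to\omega}\widehat\varphi(gv)=x(\omega v).$$
The map $\pi_\omega:X\to\B$ is linear and bounded. Since $g^*\Psi(\mu)=\Psi(g^*\mu)$, the compactness of normalized quasiconformal mappings with a fixed bound on the dilatation shows that
\begin{equation}\label{piT}
\pi_\omega(AT(\Delta))\subset T(\Delta).
\end{equation}

All measures on $\Omega$ below are complex Radon measures, with the total variation norm. For such a measure $m$ and $c\in L^1(G)$, let $m*c$ be the image of $m\otimes c\,dv$ under $(\omega,v)\mapsto\omega v$. The reproducing formula for analytic functions gives $\iint(P\mu)q\,dA=\iint\mu q\,dA$ for $q\in\Q$. Together with (\ref{av}), this says that $\check q*\kappa=\check q$ for the convolution on $G$. In particular $\kappa*\kappa=\kappa$.

\begin{lemma}\label{dual}
Under the pairing $\int x\,dm$, the dual of $X$ is isometric to
$$Y=\{m:\ m*\kappa=m\}.$$
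\end{lemma}

\begin{proof}
The space $Y$ is the annihilator of the kernel of $\PP$ in $C(\Omega)$. So it suffices to show that
$$N(x)=\inf\{\|f\|_{C(\Omega)}:\ \PP f=x\}.$$
The inequality $\le$ follows by extending $f$ to $\overline G$ with the same norm and using (\ref{av}). Conversely, let $[P\mu]=x$. Let $\eta$ run through a nonnegative approximate identity in $L^1(G)$, and put $f_\eta(g)=\int_G\widehat\mu(gv)\eta(v)dv$. Then $f_\eta\in\U$ and $\|f_\eta\|_\infty\le\|\mu\|_\infty$. Since $\kappa*\eta\to\kappa$ in $L^1(G)$, we have $\PP f_\eta\to\PP\widehat\mu$ uniformly. The function $f=f_\eta+\PP\widehat\mu-\PP f_\eta$ satisfies $\PP f=\PP\widehat\mu$ and $\|f\|_\infty\le\|\mu\|_\infty+o(1)$.
\end{proof}

Let $O=\omega G$ be an orbit. By Lemma \ref{box}(b), the map $g\mapsto\omega g$ is a Borel isomorphism of $G$ onto the $\sigma$-compact set $O$. Restriction of measures to $O$ commutes with convolution, so it maps $Y$ into $Y$. Let $Y_O$ be the set of $m\in Y$ concentrated on $O$, and put
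$$J_\omega q=\delta_\omega*\check q,\quad q\in\Q.$$
Then $J_\omega$ is an isometry of $\Q$ into $Y_O$. It is onto. Indeed, any $m\in Y_O$ is the image of a measure $\sigma$ on $G$, and $m=m*\kappa=\delta_\omega*(\sigma*\kappa)$. The function $\sigma*\kappa$ is an integral of left translates of $\kappa$, so it is of the form $\check q$. We also note that
\begin{equation}\label{J}
J_\omega\big((q\circ g)g'^2\big)=J_{\omega g^{-1}}q.
\end{equation}

The next lemma is an analogue of Forelli's theorem \cite{Fo} that analytic measures are quasi-invariant. We write $m\cdot g$ for the image of $m$ under $\omega\mapsto\omega g$.

\begin{lemma}\label{qi}
If $m\in Y$ and $g\in G$, then $|m\cdot g|$ and $|m|$ have the same null sets.
\end{lemma}

\begin{proof}
For $z\in\Delta$, put $\kappa_z(v)=\frac3\pi v'(z)^2$. We have $\kappa_z(v)=\kappa(v)(1+c(v)z)^{-4}$ with $|c(v)|<1$. Hence
$$m*\kappa_z=\sum_{j\ge0}m_jz^j,\qquad\|m_j\|\le C(j+1)^3.$$
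Let $\sigma_0=\sum_j(j+1)^{-5}|m_j|$ and write $m_j=u_j\sigma_0$. Then $\sum_j(j+1)^{-5}|u_j|=1$ almost everywhere for $\sigma_0$. So, for $\sigma_0$-almost every $\omega$, the series $\sum_ju_j(\omega)z^j$ is an analytic function in $\Delta$ which is not identically zero. By Fubini's theorem, $|m*\kappa_z|$ is equivalent to $\sigma_0$ for almost every $z$.

Now $m\cdot g=(m*\kappa)\cdot g=m*\kappa(\,\cdot\,g^{-1})$. By the chain rule, this is a nonzero multiple of $m*\kappa_z$ with $z=g^{-1}(0)$. Thus $|m\cdot g|$ is equivalent to $\sigma_0$ for almost every $g$. Given any $g_0\in G$, choose $g$ such that both $g$ and $g_0g$ have this property. Then $|m\cdot g_0|\cdot g$ and $|m|\cdot g$ are equivalent, and hence so are $|m\cdot g_0|$ and $|m|$.
\end{proof}

\subsection{The form of an isometry}
We use two known facts about $\Q$. First, $\Q$ is isomorphic to $\ell^1$ \cite{LP}, so weakly null sequences in $\Q$ tend to zero in norm. Second, every surjective linear isometry of $\Q$ has the form $q\mapsto\theta(q\circ g)g'^2$ with $|\theta|=1$ and $g\in G$; see \cite{Ko} or \cite{Ma}.

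\begin{proposition}\label{iso}
Let $L$ be a surjective complex linear isometry of $X$. Then there are a homeomorphism $\Theta$ of $\Omega$ and a continuous function $\theta:\Omega\to S^1$ such that
$$Lx(\omega)=\theta(\omega)x(\Theta(\omega)),\qquad\Theta(\omega g)=\Theta(\omega)g,\qquad\theta(\omega g)=\theta(\omega)$$
for all $x\in X$, $\omega\in\Omega$ and $g\in G$.
\end{proposition}

\begin{proof}
Two measures are mutually singular if and only if $\|m+m'\|=\|m-m'\|=\|m\|+\|m'\|$. Hence the adjoint $L^*:Y\to Y$ and its inverse preserve mutual singularity. Fix an orbit $O$. Let $V=L^*Y_O$, and let $W$ be the image under $L^*$ of $\{m\in Y:|m|(O)=0\}$. Then $Y=V\oplus W$, and every element of $V$ is singular to every element of $W$. We have the following two properties.

(1) No two nonzero elements of $V$ are mutually singular, since this is true in $\Q$.

(2) If $m\in V$, $m'\in Y$ and $m'\ll|m|$, then $m'\in V$. Indeed, write $m'=m_1+m_2$ with $m_1\in V$ and $m_2\in W$. Then $m_2$ is singular to both $m'$ and $m_1$, so $m_2=0$.

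Fix a nonzero $m\in V$. We claim that $|m|$ gives positive mass to some orbit. Choose $U$ as in Lemma \ref{box}(a), so large that
$$c_0:=\int_U|\kappa|\,dv-\int_{G\setminus U}|\kappa|\,dv>0.$$
One of the sets $\Lambda=\Lambda_j$ satisfies $|m|(\Lambda^*U)>0$. Let $\sigma$ be the image of the restriction of $|m|$ to $\Lambda^*U$ under the continuous projection $\Lambda^*U\to\Lambda^*$. For $u\in L^1(\sigma)$, the measure $(u\sigma)*\kappa$ belongs to $Y$. Splitting $\kappa$ into its parts on $U$ and off $U$, and using the injectivity in Lemma \ref{box}(a), we get
\begin{equation}\label{low}
\|(u\sigma)*\kappa\|\ge c_0\|u\|_{L^1(\sigma)}.
\end{equation}
Let $E$ be a Borel set with $|m|(E)=0$. By Lemma \ref{qi} and Fubini's theorem, the set $\{v\in G:\omega v\in E\}$ has Haar measure zero for $|m|$-almost every $\omega$. This property of $\omega$ is constant on orbits, so it also holds for $\sigma$-almost every $\omega$. Therefore $(u\sigma)*\kappa\ll|m|$, and $(u\sigma)*\kappa\in V$ by (2).

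By (\ref{low}), the space $L^1(\sigma)$ embeds isomorphically in $V$, and hence in $\Q$. If $\sigma$ had no atoms, a Rademacher sequence in $L^1(\sigma)$ would be weakly null with constant positive norm, which is impossible. So the Radon measure $\sigma$ has a point mass, and the claim follows.

Let $|m|(O')>0$ for an orbit $O'$. By (2), the restrictions of $m$ to $O'$ and to its complement belong to $V$. By (1), the second one is zero, so $m\in Y_{O'}$. Any other nonzero element of $V$ gives positive mass to $O'$ by (1), and so it lies in $Y_{O'}$ for the same reason. Conversely, every element of $Y_{O'}$ is absolutely continuous with respect to $|m|$, because a nonzero element of $\Q$ is nonzero almost everywhere. Thus $L^*Y_O=Y_{O'}$.

The description of the isometries of $\Q$ and (\ref{J}) now show that, for each $\omega\in\Omega$, there are $\theta(\omega)\in S^1$ and $\Theta(\omega)\in\Omega$ such that
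\begin{equation}\label{LJ}
L^*J_\omega=\theta(\omega)J_{\Theta(\omega)}.
\end{equation}
This pair is unique. Indeed, the orbit of $\Theta(\omega)$ is determined, and an identity $(q\circ g)g'^2=cq$ for $q=1$ and $q=z$ forces $g=e$ and $c=1$. Uniqueness and (\ref{J}) give $\Theta(\omega g)=\Theta(\omega)g$ and $\theta(\omega g)=\theta(\omega)$.

For each $q$, the map $\omega\mapsto J_\omega q$ is weak-star continuous. So (\ref{LJ}) defines a closed graph in $\Omega\times S^1\times\Omega$, and $\theta$ and $\Theta$ are continuous. The same construction for $L^{-1}$ gives the inverse of $\Theta$. Finally, for $q\equiv3/\pi$ we have $\int x\,d(J_\omega q)=\PP x(\omega)=x(\omega)$. Thus (\ref{LJ}) yields the formula for $Lx$.
\end{proof}

\section{{\bf Equivariant homeomorphisms of $\Omega$}}

\subsection{Statement of the result}
In this section $\Theta$ is a homeomorphism of $\Omega$ with $\Theta(\omega g)=\Theta(\omega)g$ for all $\omega$ and $g$.

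\begin{proposition}\label{flow}
There is a sense-preserving quasisymmetric homeomorphism $h$ of $S^1$ such that $R_h(0)=0$ and $R_h'(0)x=x\circ\Theta$ for all $x\in X$.
\end{proposition}

The difficulty is that $\Theta$ acts only at infinity, and we must recover a map between actual points of $G$. We attach an infinite ray to each point of a net, so that single points become visible in $\Omega$. A set $\Lambda\subset G$ is called a {\em net} if it is separated and $\Lambda U=G$ for some compact set $U$.

\subsection{Two lemmas}

\begin{lemma}\label{trans}
For every separated set $\Lambda$ there is a separated set $\Lambda'$ such that $\Theta(\Lambda'^*)=\Lambda^*$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be $6\delta$-separated, and put $u(g)=\min\{d(g,\Lambda),2\delta\}$. Then $u\in\U$. For $\omega\in\Omega$, take points $g_i\to\omega$ in $G$, together with nearest points of $\Lambda$, and pass to the limit. In this way we see that the zero set of $u$ in $\Omega$ is $\Lambda^*$, and that:

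(1) if $u(\omega)\le\delta$, then $u(\omega v)=0$ for some $v$ with $d(e,v)\le\delta$;

(2) if $u(\omega)=u(\omega v)=0$ and $d(e,v)\le5\delta$, then $v=e$.

\noindent Let $u'\in\U$ be a real function with $u'=u\circ\Theta$ on $\Omega$. By equivariance, $u'$ also satisfies (1) and (2). Let $\Lambda_1$ be a maximal $4\delta$-separated subset of $\{g\in G:u'(g)<\delta\}$. For $b\in\Lambda_1$, let $a(b)$ be a point at which $u'$ attains its minimum on the closed ball of radius $\delta$ about $b$. The set $\Lambda'=\{a(b):b\in\Lambda_1\}$ is $2\delta$-separated. We show that $\Lambda'^*$ is the zero set of $u'$ in $\Omega$.

Suppose that $a(b_i)\to\omega'\in\Omega$. Passing to a subnet, we may assume that $b_i\to\omega\in\Omega$. Then $u'(\omega)\le\delta$. With $v$ as in (1), we get $u'(a(b_i))\le u'(b_iv)\to0$. Hence $u'(\omega')=0$.

Conversely, let $u'(\omega)=0$ and $g_i\to\omega$. Eventually $u'(g_i)<\delta$, so $g_iv_i\in\Lambda'$ for some $v_i$ with $d(e,v_i)\le5\delta$. We may assume that $v_i\to v$. Then $\omega v\in\Lambda'^*$, so $u'(\omega v)=0$. By (2), $v=e$ and $\omega\in\Lambda'^*$.
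\end{proof}

For a map $\tau$ between separated sets, $\beta\tau$ denotes its continuous extension to their closures.

\begin{lemma}\label{ray}
There are nets $\Lambda_0'$, $\Lambda_0$ and a bijection $\psi:\Lambda_0'\to\Lambda_0$ such that $\Theta=\beta\psi$ on $\Lambda_0'^*$.
\end{lemma}

\begin{proof}
For $n\ge1$ and $0\le j<2^n$, choose $a_{n,j}\in G$ with $a_{n,j}(0)=(1-2^{-n})e^{2\pi ij/2^n}$. These elements form a net $\Lambda$. Define $\tau(a_{n,j})=a_{n+1,2j}$. Then $\tau$ is injective and $d(a,\tau(a))$ is bounded. The set $\Lambda_0=\Lambda\setminus\tau(\Lambda)$ contains all $a_{n,j}$ with $j$ odd, so it is also a net. Moreover, $\Lambda$ is the disjoint union of the infinite {\em rays}
$$r(a)=\{a,\tau(a),\tau^2(a),\dots\},\quad a\in\Lambda_0.$$

We first transfer this structure to the set $\Lambda'$ given by Lemma \ref{trans}. Write $\tau(a)=a\,c(a)$. The map $c$ has relatively compact range, so it extends continuously to $\overline\Lambda$, and $\beta\tau(\omega)=\omega c(\omega)$. Hence
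$$\Theta^{-1}\circ\beta\tau\circ\Theta(\omega)=\omega\,c(\Theta(\omega)),\quad\omega\in\Lambda'^*.$$
There is a map $c':\Lambda'\to c(\Lambda^*)$ whose extension equals $c\circ\Theta$ on $\Lambda'^*$. To obtain it, embed the compact set $c(\Lambda^*)$ in a Euclidean space, apply the Tietze theorem, and then take nearest points of $c(\Lambda^*)$. As $a\to\infty$ in $\Lambda'$, all cluster points of $ac'(a)$ lie in $\Lambda'^*$. Therefore $d(ac'(a),\Lambda')\to0$. Let $\tau'(a)$ be a point of $\Lambda'$ nearest to $ac'(a)$. Then $d(a,\tau'(a))$ is bounded, and
\begin{equation}\label{conj}
\Theta\circ\beta\tau'=\beta\tau\circ\Theta\quad\text{on }\Lambda'^*.
\end{equation}

In particular, $\beta\tau'$ is injective on $\Lambda'^*$. It follows that the set
$$Z=\{a\in\Lambda':\ \tau'(a)=\tau'(b)\text{ for some }b\ne a\}$$
is finite. Otherwise there would be $a_n\ne b_n$ tending to infinity with $\tau'(a_n)=\tau'(b_n)$, and Lemma \ref{box}(c) would give $d(a_n,b_n)\to0$.

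Suppose that the forward orbit of a point of $\Lambda'\setminus\tau'(\Lambda')$ meets $Z$. The first point of $Z$ on this orbit determines the starting point, since preimages are unique before it. So there are only finitely many such starting points. Remove them from $\Lambda'\setminus\tau'(\Lambda')$, and call the remaining set $\Lambda_0'$. The forward $\tau'$-orbits $r(a)$, $a\in\Lambda_0'$, are then infinite and pairwise disjoint, and $\tau'^{-1}(r(a))=r(a)$. We call them rays as well. By (\ref{conj}),
\begin{equation}\label{root}
\Theta(\Lambda_0'^*)=\Theta\big(\Lambda'^*\setminus\beta\tau'(\Lambda'^*)\big)=\Lambda^*\setminus\beta\tau(\Lambda^*)=\Lambda_0^*.
\end{equation}

For a subset $E$ of $\Lambda_0$ or of $\Lambda_0'$, put $r(E)=\bigcup_{a\in E}r(a)$. Call a clopen subset of $\Lambda^*$ or $\Lambda'^*$ {\em invariant} if it equals its preimage under $\beta\tau$ or $\beta\tau'$, respectively. The sets $r(E)^*$ are invariant. Since the rays are infinite, $r(E)^*$ determines $E$ exactly.

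Conversely, let $H\subset r(E)$ and suppose that $H^*$ is invariant. Then $H$ differs from its preimage by a finite set. So the indicator function of $H$ changes its value only finitely many times in total along the rays, and $H$ differs by a finite set from a union of rays. Thus the invariant clopen subsets of $r(E)^*$ are exactly the sets $r(E_1)^*$ with $E_1\subset E$. The minimal nonempty ones are the sets $r(a)^*$ with $a\in E$.

By (\ref{conj}), the maps $\Theta$ and $\Theta^{-1}$ preserve invariant clopen sets. Since $\Lambda=r(\Lambda_0)$, there is an injective map $\psi:\Lambda_0'\to\Lambda_0$ with $\Theta(r(a)^*)=r(\psi(a))^*$. For $E\subset\Lambda_0'$, the set $\Theta(r(E)^*)$ equals $r(E_1)^*$ for some $E_1\subset\Lambda_0$. Comparing the minimal invariant subsets on both sides, we get $E_1=\psi(E)$. Intersecting with (\ref{root}), we obtain
$$\Theta(E^*)=\psi(E)^*\quad\text{for every }E\subset\Lambda_0'.$$
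This means that $\Theta=\beta\psi$ on $\Lambda_0'^*$. It also shows that $\psi(\Lambda_0')$ omits only finitely many points of $\Lambda_0$. We remove these points from $\Lambda_0$, which remains a net.

Finally, $\Lambda_0^*U=\Omega$ for some compact set $U$, so $\Lambda_0'^*U=\Omega$ by (\ref{root}). The function $\min\{1,d(\,\cdot\,,\Lambda_0'U)\}$ therefore vanishes on $\Omega$ and belongs to $C_0(G)$. Hence $\Lambda_0'$ is a net.
\end{proof}

\subsection{Proof of Proposition \ref{flow}}
Let $\psi$ be as in Lemma \ref{ray}. If $a_n,b_n\to\infty$ in $\Lambda_0'$ and $g\in G$, then
\begin{equation}\label{as}
a_n^{-1}b_n\to g\quad\Longleftrightarrow\quad\psi(a_n)^{-1}\psi(b_n)\to g.
\end{equation}
Indeed, assume the left side, and let $a_n\to\omega$ along a free ultrafilter. Then $b_n\to\omega g$ along it. So both $\psi(b_n)$ and $\psi(a_n)g$ tend to $\Theta(\omega)g$ along it, and Lemma \ref{box}(c) gives the right side. The converse follows by using $\Theta^{-1}$.

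By (\ref{as}), the maps $\psi$ and $\psi^{-1}$ send pairs of points at bounded distance to pairs at bounded distance. Since $G$ is a geodesic space and both sets are nets, $\psi$ is a quasi-isometry. Hence there is a quasi-isometry $\psi_\Delta$ of $(\Delta,\rho)$ such that $\psi_\Delta(a(0))$ stays within a bounded distance of $\psi(a)(0)$. A quasi-isometry of the hyperbolic plane extends to a quasi-M\"obius homeomorphism of $S^1$, and it maps geodesic rays to within a uniformly bounded distance of geodesic rays; see \cite{GH,Va}. Let $h$ be the boundary map of $\psi_\Delta$. We claim that
\begin{equation}\label{ha}
h_a:=\psi(a)^{-1}\circ h\circ a\to\mathrm{id}\quad\text{uniformly on }S^1,\text{ as }a\to\infty\text{ in }\Lambda_0'.
\end{equation}

The map $h_a$ is the boundary map of $\psi_a=\psi(a)^{-1}\circ\psi_\Delta\circ a$. The quasi-isometry constants of $\psi_a$ do not depend on $a$. Fix $r>0$. For $\rho(0,z)\le r$, choose $b\in\Lambda_0'$ with $b(0)$ within a fixed distance of $a(z)$. Then $a^{-1}b$ stays in a compact set. By (\ref{as}), the distance between $a^{-1}b$ and $\psi(a)^{-1}\psi(b)$ tends to $0$ as $a\to\infty$, uniformly in $z$. So there is a constant $C$, independent of $r$, such that $\rho(\psi_a(z),z)\le C$ whenever $\rho(0,z)\le r$ and $a$ is sufficiently far from $e$.

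For such $a$ and any $\xi\in S^1$, consider the point at distance $r$ from $0$ on the radius to $\xi$. It lies within a distance $C'$ of the radius to $h_a(\xi)$, where $C'$ is independent of $r$, $a$ and $\xi$. Letting $r\to\infty$ proves (\ref{ha}). In particular, $h$ is sense-preserving and quasisymmetric.

Let $w$ be the Douady--Earle extension of $h$. This extension is quasiconformal and commutes with composition by elements of $G$ on both sides. Also, uniform convergence of boundary homeomorphisms gives locally uniform convergence of the extensions and their derivatives \cite{DE}. So (\ref{ha}) implies that
$$w_a:=\psi(a)^{-1}\circ w\circ a\to\mathrm{id}\quad\text{in }C^1\text{ on compact subsets of }\Delta.$$
Since $\Lambda_0'$ is a net, the complex dilatation of $w$ vanishes at infinity. Put $w^*\mu=(\mu\circ w)\overline{\partial w}/\partial w$. By the chain rule, the dilatation of $f^\mu\circ w$ differs from $w^*\mu$ by a function vanishing at infinity. Hence
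\begin{equation}\label{Rh}
R_h([\Psi(\mu)])=[\Psi(w^*\mu)].
\end{equation}
Thus $R_h(0)=0$, and $R_h'(0)x=[Pw^*\varphi]$ for $x=[\varphi]$ with $\varphi\in\B$.

Let $a\in\Lambda_0'$ tend to $\omega\in\Lambda_0'^*$. Then $\psi(a)\to\Theta(\omega)$. So the bounded functions $a^*w^*\varphi=w_a^*(\psi(a)^*\varphi)$ converge locally uniformly to $\pi_{\Theta(\omega)}x$. Applying $P$ and using (\ref{locP}), we find $\pi_\omega R_h'(0)x=\pi_{\Theta(\omega)}x$. In other words, $R_h'(0)x=x\circ\Theta$ on $\Lambda_0'^*G=\Omega$. \qed

\section{{\bf Proof of Theorem \ref{aut}}}

\subsection{Moving a Beltrami coefficient to infinity}
Call a sequence $(g_n)$ in $G$ {\em sparse} if the disks $D(g_n(0),2n)$ are pairwise disjoint. For such a sequence, put $\eta_n(z)=\max\{0,1-\rho(0,z)/n\}$ and
$$\mathbf s\mu=\sum_{n\ge1}(g_n^{-1})^*(\eta_n\mu),\quad\mu\in L^\infty(\Delta).$$
The terms have disjoint supports, so $\mathbf s$ is a linear operator of norm at most $1$.

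\begin{lemma}\label{sp}
{\rm (a)} If $\mu\in M(\Delta)$, then $g_n^*\Psi(\mathbf s\mu)\to\Psi(\mu)$ pointwise. Hence $\pi_\omega[\Psi(\mathbf s\mu)]=\Psi(\mu)$ for every $\omega\in\{g_n\}^*$.

{\rm (b)} If $\mu\in L^\infty(\Delta)$ and $P\mu=0$, then $[P\mathbf s\mu]=0$.
\end{lemma}

\begin{proof}
We have $g_n^*\mathbf s\mu=\eta_n\mu$ in $D(0,n)$. So (a) follows from Lemma \ref{loc}.

For (b), Lemma \ref{slow} applied to the path $t\mu$ gives $\|P(\eta_n\mu)\|_\infty\to0$. Fix $r>0$ and $n_0>r$. If $z$ is close enough to $S^1$, then $D(z,r)$ meets the support of at most one term of $\mathbf s\mu$, and that term has index $n\ge n_0$. By (\ref{locP}),
$$|P\mathbf s\mu(z)|\le\sup_{n\ge n_0}\|P(\eta_n\mu)\|_\infty+3\|\mu\|_\infty A_0(\Delta\setminus D(0,r)).$$
The right side is arbitrarily small for large $r$, which proves (b).
\end{proof}

\subsection{The unimodular factor}
Let $F$ be a biholomorphic automorphism of $AT(\Delta)$ with $F(0)=0$. By Lemma \ref{inf}, Proposition \ref{iso} applies to $L=F'(0)$. Let $\theta$ and $\Theta$ be as in that proposition. Then
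\begin{equation}\label{piL}
\pi_\omega\circ L=\theta(\omega)\pi_{\Theta(\omega)},\quad\omega\in\Omega.
\end{equation}

\begin{lemma}\label{one}
We have $\theta\equiv1$.
\end{lemma}

\begin{proof}
By Urysohn's lemma, every nonempty open subset of $\Omega$ contains $E^*$ for some unbounded set $E\subset G$. Such a set contains a sparse sequence. Since $\theta$ is continuous, it suffices to treat a point $\omega$ with $\Theta(\omega)\in\{g_n\}^*$ for a sparse sequence $(g_n)$. Write $\theta=\theta(\omega)$, and define
$$H(\mu)=\pi_\omega F([\Psi(\mathbf s\mu)]),\quad\mu\in M(\Delta).$$
By (\ref{piT}), $H$ is a holomorphic map into $T(\Delta)$. Write the Taylor expansions of $\Psi$ and $F$ as
$$\Psi(\mu)=P\mu+\Psi_2(\mu,\mu)+\cdots,\qquad F(x)=Lx+F_2(x,x)+\cdots,$$
where $\Psi_2$ and $F_2$ are bounded symmetric bilinear maps. By (\ref{piL}) and Lemma \ref{sp}(a),
\begin{equation}\label{H}
H(\mu)=\theta\Psi(\mu)+\mathbf A(\mu,\mu)+O(\|\mu\|_\infty^3),
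\end{equation}
where $\mathbf A(\mu,\nu)=\pi_\omega F_2([P\mathbf s\mu],[P\mathbf s\nu])$. By Lemma \ref{sp}(b), $\mathbf A(\mu,\nu)=0$ whenever $P\mu=0$.

Let $\mu=\bar q/|q|$ for a nonzero $q\in\Q$. By Proposition \ref{known}(iii), we have $H(\lambda\mu)=\Psi(\nu(\lambda))$ for a holomorphic $\nu:\Delta\to M(\Delta)$ with $\nu(0)=0$. We argue as in \cite{EKK}. The Schwarz lemma gives $\|\nu(\lambda)/\lambda\|_\infty\le1$, and (\ref{H}) gives $P\nu'(0)=\theta P\mu$. So the analytic function
$$\lambda\mapsto\iint_\Delta\frac{\nu(\lambda)}{\lambda}\,q\,dA$$
has modulus at most $\|q\|_{L^1}$ and takes the value $\theta\|q\|_{L^1}$ at $0$. It is therefore constant, which forces $\nu(\lambda)=\theta\lambda\mu$. Thus $H(\lambda\mu)=\Psi(\theta\lambda\mu)$. Comparing the coefficients of $\lambda^2$ with the help of (\ref{H}), we get
$$\mathbf D(\mu,\mu)=0,\qquad\text{where}\quad\mathbf D:=(\theta^2-\theta)\Psi_2-\mathbf A.$$

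Take $q(z)=e^{2tz}$ with $t\in\mathbb C$, so that $\mu=e^{\bar t\bar z-tz}$. Expand $\mathbf D(\mu,\mu)$ in powers of $t$ and $\bar t$. The constant term and the coefficient of $t\bar t$ give
$$\mathbf D(1,1)=0,\qquad\mathbf D(z,\bar z)+\mathbf D(|z|^2,1)=0.$$
Hence $\mathbf D(z,\bar z)+\mathbf D(|z|^2-\frac12,1)=0$. The functions $z$ and $|z|^2-\frac12$ have integral zero against every $z^j$, $j\ge0$, so they lie in the kernel of $P$. The terms containing $\mathbf A$ therefore vanish, and
\begin{equation}\label{key}
(\theta^2-\theta)\left[\Psi_2(z,\bar z)+\Psi_2(|z|^2-\tfrac12,1)\right]=0.
\end{equation}

It remains to check that the bracket is not zero. By (\ref{psi}) and (\ref{neu}), if $\iint_\Delta\mu\,dA=0$, then the coefficient of $3(1-|z|^2)^2\bar z^2$ in $\Psi_2(\mu,\nu)$ is
$$\frac5\pi\iint_\Delta(\mu\,\mathbf S\nu+\nu\,\mathbf S\mu)\,\zeta^2\,dA(\zeta).$$
The Cauchy transforms of $1$, $\bar z$, $z$ and $|z|^2$, extended by zero, are equal in $\Delta$ to $\bar z$, $\bar z^2/2$, $|z|^2-1$ and $z\bar z^2/2$. So, in $\Delta$,
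$$\mathbf S1=\mathbf S\bar z=0,\qquad\mathbf Sz=\bar z,\qquad\mathbf S|z|^2=\bar z^2/2.$$
The corresponding coefficient of the bracket in (\ref{key}) is therefore
$$\frac5\pi\iint_\Delta\left(|\zeta|^4+\frac12|\zeta|^4\right)dA(\zeta)=\frac52.$$
Hence $\theta^2=\theta$, that is, $\theta=1$.
\end{proof}

\subsection{End of the proof}
Let $F$ be any biholomorphic automorphism of $AT(\Delta)$. Since the right translations act transitively, we may assume that $F(0)=0$. By Lemma \ref{one}, we have $F'(0)x=x\circ\Theta$. By Proposition \ref{flow}, there is $h$ such that $\widetilde F=R_h^{-1}\circ F$ fixes $0$ and has the identity as its derivative there.

We now use Cartan's uniqueness argument. Suppose that $\widetilde F_j$ is the first nonzero homogeneous term of $\widetilde F$ of degree $j\ge2$. Then the $n$-th iterate of $\widetilde F$ has the term $n\widetilde F_j$ in degree $j$. This contradicts the Cauchy estimates, because $AT(\Delta)$ is bounded. So $\widetilde F$ is the identity near $0$, and hence on the connected set $AT(\Delta)$. Thus $F=R_h$.

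For uniqueness, it suffices to show that $h=\mathrm{id}$ whenever $R_h=\mathrm{id}$. Since $R_h(0)=0$, the map $h$ has a quasiconformal extension $w$ whose dilatation vanishes at infinity, and (\ref{Rh}) holds. Suppose that $h(\xi)\ne\xi$ for some $\xi\in S^1$. Choose a sparse sequence such that the disks $D(g_n(0),2n)$ shrink to $\xi$ in the Euclidean metric, and let $\mu=\mathbf s(\frac12)$. By Lemma \ref{sp}(a),
$$|\Psi(\mu)(g_n(0))|\to|\Psi(\tfrac12)(0)|=\tfrac32.$$
On the other hand, the support of $w^*\mu$ accumulates on $S^1$ only at $h^{-1}(\xi)\ne\xi$. So $\Psi(w^*\mu)(g_n(0))\to0$ by Lemma \ref{loc}. Hence $[\Psi(w^*\mu)]\ne[\Psi(\mu)]$, a contradiction. Theorem \ref{aut} is proved. \qed

\section{{\bf Final remarks}}
Theorem \ref{lift} has a simple formulation in terms of the multiplier operators of \cite{J}. For $\alpha>1$, let $\mathcal H_\alpha$ be the space of analytic functions in $L^2(\Delta,(1-|z|^2)^{\alpha-2}dA)$. For an analytic function $\phi$, let $\mathbf M_\phi:\mathcal H_\alpha\to\mathcal H_{\alpha+4}$ be multiplication by $\phi$. Its norm is comparable to $\sup(1-|z|^2)^2|\phi(z)|$. It is compact exactly when $(1-|z|^2)^2\phi(z)\to0$ as $|z|\to1$; the proof in \cite[Section 4]{J} applies to every bounded multiplier. So $AT(\Delta)$ is the set of Schwarzian multipliers of quasiconformally extendible univalent functions, taken modulo compact operators. Here univalent functions may have a pole. We apply Theorem \ref{lift} with $\mu_0=0$ and take $f_\lambda(z)=1/f^{\nu(\lambda)}(1/z)$. The Schwarz lemma then gives

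\begin{theorem}
Let $\mathbf M_{\phi_\lambda}$, $\lambda\in\Delta$, be a holomorphic family of bounded multipliers such that $\mathbf M_{\phi_0}$ is compact. Suppose that each $\mathbf M_{\phi_\lambda}$ is a compact perturbation of $\mathbf M_{S_f}$ for some univalent $f$ in $\Delta$ with a quasiconformal extension to $\widehat{\mathbb C}$. Then there is a holomorphic family of univalent functions $f_\lambda$ in $\Delta$ such that $\mathbf M_{\phi_\lambda}-\mathbf M_{S_{f_\lambda}}$ is compact, and $f_\lambda$ has a quasiconformal extension whose dilatation is bounded by $|\lambda|$.
\end{theorem}

\begin{remark}
For other quotients of this kind, the description of the automorphisms depends on the axioms of set theory. Under the continuum hypothesis, $\beta\mathbb N\setminus\mathbb N$ has homeomorphisms which are not induced by maps of $\mathbb N$ \cite{Ru}. The existence of outer automorphisms of the Calkin algebra is independent of the usual axioms \cite{Fa,PW}. Theorem \ref{aut} needs no additional axiom. The reason is the exponential growth of the hyperbolic plane, which leaves room for the disjoint rays of Lemma \ref{ray}.
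\end{remark}

\begin{remark}
Theorems \ref{lift} and \ref{kob} and Lemma \ref{inf} hold for all hyperbolic surfaces. In particular, every biholomorphic map between two asymptotic Teichm\"uller spaces is an isometry for their Teichm\"uller metrics. We have determined the automorphism group only for the universal space.
\end{remark}

\end{document}
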